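\documentclass[prd,aps,onecolumn,nofootinbib]{revtex4}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Delay of scalar collapse in AdS near quasi-periodic solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a massless scalar field coupled to gravity in four-dimensional
anti-de Sitter spacetime, assuming spherical symmetry. Simulations have
suggested that data of amplitude $\epsilon$ near certain quasi-periodic
solutions outlive the usual collapse time $1/\epsilon^2$. We prove this for the
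full Einstein equations. If a quasi-periodic solution passes a linear spectral
test, then all data within a small relative distance $\eta$ of it remain close
to it, and form no horizon, for a time of order at least
$\epsilon^{-2}(\eta+\epsilon^2)^{-1}$. We construct a quasi-periodic family at
every normal mode, without truncating the spectrum, and show that the mode and
the nearby members of its family pass the test. In particular, these data
survive for a time of order at least $1/\epsilon^4$. We do not prove stability
for all time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bizo\'n and Rostworowski found numerically that a scalar pulse of small
amplitude $\epsilon$ in anti-de Sitter (AdS) spacetime can form a black hole at
a time $t_c\propto1/\epsilon^2$~\cite{BR}. Moschidis has since proved the
instability of AdS for null dust and for massless Vlasov matter~\cite{Mos}.
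Other scalar data appear not to collapse, and they are said to lie in islands
of stability~\cite{DHMS,MR,BLL}.

The usual explanation of these islands comes from the two-time framework (TTF),
which keeps only the resonant cubic couplings among the normal
modes~\cite{TTF,CEV,BGLL}. Its equilibria are called quasi-periodic (QP)
solutions. Green, Maillard, Lehner, and Liebling computed QP families around
single modes in a truncated TTF system, and found the members they sampled to
be linearly stable~\cite{GMLL}. Liebling and Khanna evolved QP and nearly QP
data with the full equations up to $t=500$~\cite{LK}. They saw departures from
the $1/\epsilon^2$ law, which they regarded as inconclusive evidence of
stability. Later computations found collapse times growing with higher powers
of $1/\epsilon$~\cite{CDF}, as well as solutions with several
frequencies~\cite{CSW}.

Simulations cannot reach the limit $\epsilon\to0$, and the TTF is designed only
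for times of order $1/\epsilon^2$. Dimitrakopoulos and Yang showed, under
abstract Lipschitz hypotheses, that noncollapsing behavior persists as
$\epsilon\to0$ for fixed multiples of that time. They stress that their
argument stops there~\cite{DY}. Chatzikaleas and Smulevici proved stability of
periodic solutions over exponentially long times, but for semilinear fields on
a fixed AdS background~\cite{CS1}. For the gravitating field they have obtained
formulas and asymptotics for the mode couplings~\cite{CS2}. We know of no
published lower bound on $t_c$ for single-mode or QP data of the present system
with a power higher than $1/\epsilon^2$.

Here we prove such a bound, for every dominant mode. There are three obstacles.
The equations are quasilinear, so a direct normal form loses derivatives. The
conserved mass is too weak to prevent concentration at the origin. Finally, the
QP solutions that we construct at excited modes are saddle points of the TTF
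Hamiltonian, so infinitely many possible resonances must be excluded.

Several of our tools are borrowed. We correct the energy instead of the
unknown, following Ref.~\cite{HITW}, and we modulate the phases as in
Ref.~\cite{Wei}. The spectral test is based on Krein's notion of strong
stability. Bifurcation from single modes was studied for the simpler conformal
flow in Ref.~\cite{BHP}. A lifetime inversely proportional to the distance from
a quasi-periodic wave was obtained for rotating fluids in Ref.~\cite{FFM}.

\section{Dynamical System}\label{system}

We use the variables and the boundary time gauge of Ref.~\cite{LK}. The metric is
\begin{equation}
ds^2=\frac{1}{\cos^2x}\left(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\,d\Omega^2\right),
\qquad 0\le x<\frac\pi2 .
\end{equation}
With $c=Ae^{-\delta}$, $\Phi=\phi'$, and $\Pi=\dot\phi/c$, the field equations read
\begin{gather}
\dot\Phi=(c\Pi)',\qquad \dot\Pi=\cot^2x\,(\tan^2x\,c\Phi)',\qquad
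\delta'=-\sin x\cos x\,(\Phi^2+\Pi^2),\\
A'=\frac{1+2\sin^2x}{\sin x\cos x}(1-A)+A\delta' .
\end{gather}
The origin is regular, with $A=1$ there, and $\phi$ and $\delta$ vanish at
$x=\pi/2$. As usual, the equation for $\dot A$ follows from these.

We scale out the amplitude by writing
\[
\tan x\,(\Phi,\Pi)=\epsilon\sqrt{\pi/2}\;z,\qquad z=(q,p),
\]
and we set $\nu=\cos^3x/\sin x$ and $W=-\nu'=\csc^2x+\cos2x$. The constraints
give $c'=W(e^{-\delta}-c)/\nu$ and
$[(e^{-\delta}-c)/\nu]'=\frac\pi2\epsilon^2|z|^2e^{-\delta}$. Hence
\begin{equation}\label{eq:b}
\delta=\frac\pi2\epsilon^2\int_x^{\pi/2}\nu|z|^2,\qquad c=1+\epsilon^2b[z],\qquad
b[z]=-\frac\pi2\int_x^{\pi/2}dy\,W(y)\int_0^y|z|^2e^{-\delta},
\end{equation}
and the full system becomes
\begin{equation}\label{eq:full}
\dot z=Dz+\epsilon^2X(z),\qquad X(z)=D(b[z]z),\qquad
D(q,p)=\Big(p'-\frac{2p}{\sin2x},\;q'+\frac{2q}{\sin2x}\Big).
\end{equation}
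We write $b_0$ for $b$ at $\epsilon=0$ and expand $X=X_0+\epsilon^2X_1+\cdots$,
so that $X_0$ is cubic and $X_1$ is quintic. The constraints also give
$c=\nu\int_0^x(1/\nu)'e^{-\delta}$. This is a weighted mean of $e^{-\delta}$, so
\begin{equation}\label{eq:A}
A\ge c\ge e^{-\delta(0,t)} .
\end{equation}
A horizon corresponds to $A\to0$. We let $t_c$ be the first time at which
$\min_xA$ reaches $0.01$, the threshold of Ref.~\cite{LK}, or at which the
solution ceases to exist in the space $\cH^1$ defined next.

The normal modes have frequencies $\omega_j=2j+3$, $j\ge0$, and profiles
\begin{equation}\label{eq:modes}
q_j=\mathsf n_j(\omega_j\cos\omega_jx-\cot x\sin\omega_jx),\qquad
p_j=\mathsf n_j(\omega_j\sin\omega_jx-\tan x\cos\omega_jx),
\end{equation}
where $\mathsf n_j^2=4/[\pi(\omega_j^2-1)]$. Each family is an orthonormal basis
of $L^2(0,\pi/2)$. We identify $z$ with the complex amplitudes
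$z_j=\int(qq_j+ipp_j)$, on which $D$ acts as $-i\omega_j$. Let $\cH^r$ be the
real Hilbert space with norm
\[
\|z\|_r^2=\sum_j\omega_j^{2r}|z_j|^2,
\]
and let $\cH^\infty=\bigcap_r\cH^r$. Gradients refer to the inner product
$\langle\cdot,\cdot\rangle$ of $\cH^0$. The symplectic form is
$\sigma(u,\tilde u)=\langle D^{-1}u,\tilde u\rangle$. We solve
Eq.~(\ref{eq:full}) in $\cH^1$. This amounts to two derivatives of $\phi$, as in
the local theory of Ref.~\cite{HS}.

Let $\Av$ denote the mean over $s\in[0,2\pi]$. The TTF Hamiltonian is
\begin{equation}\label{eq:H}
H(z)=\Av\frac1\pi\int_0^{\pi/2}W\,M[e^{sD}z]^2\,dx,\qquad
M[z](x)=\frac\pi2\int_0^x|z|^2 .
\end{equation}
Indeed, differentiation gives $\Av e^{-sD}X_0(e^{sD}z)=-\frac12D\nabla H(z)$. Let
$J=D|D|^{-1}$, which multiplies each amplitude by $-i$. By the selection rule of
Ref.~\cite{CEV}, recovered in Section~\ref{couplings}, $H$ is invariant under
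\[
R_\theta=\exp(\theta_1D+\theta_2J).
\]
The associated charges are $E=\sum|z_j|^2$ and $N=\sum|z_j|^2/\omega_j$, and the
temperature is $T=E/N$.

A \emph{QP solution} is a nonzero $\zeta\in\cH^\infty$ with real amplitudes such that
\begin{equation}\label{eq:QP}
\tfrac12\nabla H(\zeta)=(\Omega+\chi|D|^{-1})\zeta
\end{equation}
for some real $\Omega$ and $\chi$. Its orbit $\mathcal O=\{R_\theta\zeta\}$ is a
torus of dimension $\ell$. A single mode has $\ell=1$, and in that case we take
$\chi=0$ and omit $\theta_2$. Otherwise $\ell=2$. The tangent space $\cT$ at
$\zeta$ is spanned by $\mathsf t_1=D\zeta$ and, if $\ell=2$,
$\mathsf t_2=J\zeta$. In the corotating frame, the linearized TTF flow is
generated by
\begin{equation}
\cL=-D\cK,\qquad \cK=\tfrac12\nabla^2H(\zeta)-\Omega-\chi|D|^{-1}.
\end{equation}
The operator $\cL$ is skew for $\sigma$, and it vanishes on $\cT$.

\section{Results}\label{results}

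We call a QP solution \emph{strongly stable} if it passes the following test.
\begin{enumerate}
\item[(i)] There is a $\sigma$-orthogonal splitting $\cH^0=G\oplus V\oplus V'$,
where $G$ and $V$ are finite-dimensional $\cL$-invariant subspaces of $\cH^1$,
$\cT\subset G$, and $\dim G=2\ell$. The form $\langle\cK u,u\rangle$ is definite
on $V$ and uniformly definite on $V'$, possibly with different signs.
\item[(ii)] If $\ell=2$, neither $2i\chi$ nor $4i\chi$ is an eigenvalue of the
complexified operator $\cL$.
\end{enumerate}
Condition (i) separates oscillations of positive and negative energy. Condition
(ii) prevents resonant forcing by the quintic terms which violate the
conservation of $N$. Both conditions involve only the linearized TTF, but
together they control the full equations.

\begin{theorem}\label{thm:main}
Let $\zeta$ be a QP solution. There are positive constants $c_1$, $C_1$, and
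$\rho_1$, depending only on $\zeta$, with the following property. Suppose that
$\epsilon>0$, that $\operatorname{dist}_{\cH^1}(z(0),\mathcal O)\le\eta$, and that
$\rho=\eta+\epsilon^2\le\rho_1$.
\begin{enumerate}
\item[(a)] If $\zeta$ is strongly stable, the solution of Eq.~(\ref{eq:full})
exists and satisfies
\begin{equation}\label{eq:main}
\operatorname{dist}_{\cH^1}(z(t),\mathcal O)\le C_1\rho,\qquad A\ge1-C_1\epsilon^2
\qquad\text{for }\ |t|\le\frac{c_1}{\epsilon^2(\eta+\epsilon^2)} .
\end{equation}
\item[(b)] With no stability assumption, $t_c\ge c_1\epsilon^{-2}\log(1/\rho)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:families}
For every $k\ge0$, the single mode $\zeta_j=\delta_{jk}$ is strongly stable. A
continuous family of strongly stable QP solutions with $\ell=2$ issues from it.
Their amplitudes satisfy $\zeta_j=O(e^{-\omega_j})$, and their temperatures fill
an interval $\omega_k<T<T_k$ with $T_k>\omega_k$.
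\end{theorem}

Taking $\eta=O(\epsilon^2)$, we find for each of these solutions, and for an
open set of data around it, that
\begin{equation}
t_c\ge \mathrm{const}/\epsilon^4 .
\end{equation}
More generally, $\epsilon^2t_c\to\infty$ along any family of data for which
$\eta\to0$ as $\epsilon\to0$, however slowly.

The theorems also apply to the approximate QP data of Ref.~\cite{LK}, which have
mode amplitudes $\epsilon e^{-\mu|j-k_{\rm d}|}$. For $\mu\ge1$ these lie at
relative distance $O(e^{-\mu})$ from the mode $k_{\rm d}$. So for each
$k_{\rm d}$, all large $\mu$, and all small $\epsilon$,
\begin{equation}
t_c\ge\frac{\mathrm{const}}{\epsilon^2(e^{-\mu}+\epsilon^2)},
\end{equation}
with a constant that depends only on $k_{\rm d}$. If such a family does follow a
$1/\epsilon^2$ law, the coefficient must grow at least exponentially with $\mu$.

These statements have limits. For fixed $\eta>0$, the time in
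Eq.~(\ref{eq:main}) is only a large multiple of $1/\epsilon^2$, so we do not
obtain an island of fixed radius that lasts forever. We do not claim that the
exponent $4$ is optimal. We have also not evaluated the constants, and so we do
not certify the particular values $T=13.1$ and $\mu=1.75$ used in
Ref.~\cite{LK}.

We prove Theorem~\ref{thm:main} in Section~\ref{nonlinear} and
Theorem~\ref{thm:families} in Section~\ref{spectral}.

\section{Nonlinear Aspects}\label{nonlinear}

\subsection{Why is no derivative lost?}

The nonlinearity is a transport operator on a circle, up to bounded terms. To
show this we begin with
\[
\|z\|_1^2=\int_0^{\pi/2}\Big(q'^2+p'^2+\frac{2q^2}{\sin^2x}+\frac{2p^2}{\cos^2x}\Big)dx .
\]
By Hardy's inequality, $\cH^1=H_0^1\times H_0^1$. In particular
$\|z/x\|_{L^2}\lesssim\|z\|_1$ and $|z|\lesssim\sqrt x\,\|z\|_1$. Let $\cM$ be the
space of functions on $(0,\pi/2)$ with norm
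\[
\|b\|_\cM=\|b\|_\infty+\|b'\|_\infty+\|\sqrt x\,b''\|_{L^2}.
\]
Writing $\check z=(p,q)$, we have
\begin{equation}\label{eq:comm}
D(bz)=bDz+b'\check z,\qquad
\langle z,D(bz)\rangle=\tfrac12\langle z,b'\check z\rangle,\qquad
\|b'\check z\|_1\lesssim\|b\|_\cM\|z\|_1 .
\end{equation}
It follows that $b\in\cM$ acts boundedly on $\cH^0$, $\cH^1$, and $\cH^2$, and
that for $z\in\cH^2$
\begin{equation}\label{eq:basic}
|\langle Dz,D^2(bz)\rangle|\lesssim\|b\|_\cM\|z\|_1^2 .
\end{equation}

\begin{lemma}\label{lem:b}
The map $(z,\epsilon^2)\mapsto b[z]$ is smooth from $\cH^1\times\mathbb R$ to
$\cM$, with derivatives bounded on bounded sets. Hence $X$ is smooth from
$\cH^2\times\mathbb R$ to $\cH^1$. On bounded sets of $\cH^1$,
\begin{equation}\label{eq:lip}
|b[z]-b[\tilde z]|+x\,|b[z]'-b[\tilde z]'|\lesssim\|z-\tilde z\|_0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\int\nu|z||\tilde z|\lesssim\|z\|_0\|\tilde z\|_1$, the factor
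$e^{-\delta}$ depends smoothly on $(z,\epsilon^2)$ in $L^\infty$. It therefore
suffices to bound in $\cM$ the function $\beta$ with $\beta(\pi/2)=0$ and
$\beta'=W\int_0^x(z\cdot\tilde z)g$, where $|g|\le1$. From $W\lesssim x^{-2}$ and
$|W'|\lesssim x^{-3}$ we get
\[
|\beta'|\lesssim\int_0^x\frac{|z||\tilde z|}{y^2},\qquad
\sqrt x\,|\beta''|\lesssim\|\tilde z\|_1\Big(\frac{|z|}x+\frac1x\int_0^x\frac{|z|}y\Big),
\]
and Hardy's inequality bounds both. Also
$|\beta|+x|\beta'|\lesssim\int|z||\tilde z|/y\lesssim\|z\|_0\|\tilde z\|_1$, which
gives Eq.~(\ref{eq:lip}).
\end{proof}

The same bounds show that $\nabla H$ is a bounded cubic map on $\cH^1$. They
also show that $\nabla^2H(z)$ is bounded on both $\cH^0$ and $\cH^1$, and
depends continuously on $z\in\cH^1$ in both operator norms.

We pass to the circle by the classical Darboux transformation visible in
Eq.~(\ref{eq:modes}). Define
\[
f(x)=\sum_j\mathsf n_j\,(\re z_j\,\sin\omega_jx-\operatorname{Im}z_j\,\cos\omega_jx),
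\]
with odd and even parts $f_o$ and $f_e$. Then $q=f_o'-f_o\cot x$ and
$p=f_e'+f_e\tan x$, so
\begin{equation}\label{eq:square}
q^2=f_o'^2-f_o^2-(f_o^2\cot x)',\qquad p^2=f_e'^2-f_e^2+(f_e^2\tan x)' .
\end{equation}
We represent $z$ by $u=f'$. Then $\cH^r$ becomes, with an equivalent norm, the
subspace of the Sobolev space $H^r$ spanned by the harmonics $3,5,7,\dots$. The
operator $D$ becomes $\partial_x$, and $J$ becomes the Hilbert transform up to
sign.

Extend $b$ to be even and $\pi$-periodic, and write
$\oint=\frac14\int_0^{2\pi}dx$. Equation~(\ref{eq:square}) gives
\begin{equation}\label{eq:pair}
\langle bz,\tilde z\rangle=\oint\big[b(f'\tilde f'-f\tilde f)+b'(f_o\cot x-f_e\tan x)\tilde f\,\big].
\end{equation}
Let $g$ be related to $bz$ as $f$ is to $z$, and let $\mathsf P$ remove the first
harmonic. Equation~(\ref{eq:pair}) says that
\[
g''=\mathsf P\big[(bu)'+bf-b'(f_o\cot x-f_e\tan x)\big]-g .
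\]
Thus $D(bz)$ is represented by $(bu)'+B_bu$, where
\begin{equation}\label{eq:Bb}
\|B_bu\|_{L^2}\lesssim\|b\|_{W^{1,\infty}}\|u\|_0,\qquad
\|B_bu\|_{H^1}\lesssim\big(\|b\|_\infty+\|b'/\sin2x\|_{W^{1,\infty}}\big)\|u\|_0 .
\end{equation}
The first bound uses Hardy's inequality. It shows that the representative of
$bz$ differs from $bu$ by an operator bounded from $\cH^0$ to $H^1$. Applying
this to $bDz$ in Eq.~(\ref{eq:comm}), we find that
\begin{equation}\label{eq:transport}
D(bz)\ \text{ is represented by }\ bu'+O_{H^1}\big(\|b\|_\cM\|u\|_1\big).
\end{equation}

The local theory now follows. By Eq.~(\ref{eq:basic}), the mode truncations of
Eq.~(\ref{eq:full}) are bounded in $\cH^1$ for a time depending only on
$\epsilon$ and $\|z(0)\|_1$. A subsequence converges in $C(\cH^0)$, and the limit
is a solution by Eq.~(\ref{eq:lip}). Equations~(\ref{eq:comm})
and~(\ref{eq:lip}) give a Gronwall estimate in $\cH^0$ for the difference of two
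solutions, and hence uniqueness.

Friedrichs' lemma~\cite{Fri} states that, for Lipschitz $b$, the commutator of
$b\partial_x$ with a mollifier is uniformly bounded on $L^2$ and tends strongly
to zero. Differentiating once gives the same on $H^1$. By
Eq.~(\ref{eq:transport}), the solution is therefore continuous in $\cH^1$, and
$\cH^1$ energy estimates may be derived as if it lay in $\cH^2$. The solution
continues for as long as $\|z\|_1$ stays bounded.

We call a quadratic form on $\cH^1$ \emph{admissible} if
\begin{equation}\label{eq:adm}
Q(u)=\oint a\,u'^2+U(u,u),
\end{equation}
where $a$ is Lipschitz and the bilinear form $U$ is bounded on both
$\cH^0\times\cH^1$ and $\cH^1\times\cH^0$. We write $Q(\cdot,\cdot)$ for the
symmetric polarization. Since $\oint au'(bu')'=\frac12\oint(ab'-a'b)u'^2$,
Eq.~(\ref{eq:transport}) shows that admissible forms lose no derivative:
\begin{equation}\label{eq:noloss}
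|Q(z,D(bz))|\lesssim\|b\|_\cM\|z\|_1^2 .
\end{equation}

\subsection{Linearized Flow}

Fix a strongly stable $\zeta$. Put $Z_0(\theta)=R_\theta\zeta$ and
$L(\theta)=dX_0(Z_0(\theta))$. We abbreviate $(\theta_1+s,\theta_2)$ to
$\theta+s$ and $\partial/\partial\theta_i$ to $\partial_i$.

\begin{lemma}\label{lem:L}
On the circle, $L(\theta)u=(b(\theta)u)'+B(\theta)u$, where
$b(\theta)=b_0[Z_0(\theta)]\in W^{2,\infty}$ and $B(\theta):\cH^0\to H^1$ is
bounded. Both depend smoothly on $\theta$. Moreover
\begin{equation}\label{eq:Lbar}
R_\theta\cL R_\theta^{-1}u=(vu)'+\chi Ju+\bar Bu,
\end{equation}
where $v(\theta,x)$ is smooth and nowhere zero, and
$\bar B(\theta):\cH^r\to H^{r+1}$ is bounded and smooth in $\theta$ for every
integer $r$.
\end{lemma}

\begin{proof}
The components of $Z_0$ are smooth on $[0,\pi/2]$ and vanish at both ends. So
\[
\frac{b'}{\sin2x}=\frac{\cos x\,(1+2\sin^2x)\,M[Z_0]}{2\sin^3x}
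\]
is smooth there, and the second bound in Eq.~(\ref{eq:Bb}) applies. The
remaining part of $Lw$ is $D(\beta Z_0)=\beta DZ_0+\beta'\check Z_0$, with
$\beta'=\pi W\int_0^xZ_0\cdot w$. Since $|Z_0|\lesssim x$, we have
$|\beta'|\lesssim x^{-1}\int_0^x|w|$ and
$x|\beta''|\lesssim|w|+x^{-1}\int_0^x|w|$. Hardy's inequality then gives
$\|D(\beta Z_0)\|_1\lesssim\|w\|_0$. The same estimates hold for all $\theta$
derivatives.

Next,
\begin{equation}\label{eq:avL}
R_\theta\cL R_\theta^{-1}=\Av e^{-sD}L(\theta+s)e^{sD}+\Omega D+\chi J .
\end{equation}
This is Eq.~(\ref{eq:Lbar}) with $v=\Omega+\Av b(\theta+s,x-s)$ and
$\bar B=\Av e^{-sD}B(\theta+s)e^{sD}$. These averages obey
$\partial_xv=\partial_1v$ and $[\partial_x,\bar B]=\partial_1\bar B$. Smoothness
in $\theta$ thus gives the stated regularity.

Finally, $\langle\cK u,u\rangle$ equals $-\oint vu^2$ plus a compact form. If $v$
had a zero, normalized wave packets concentrating there would tend weakly to
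zero with $\langle\cK u,u\rangle\to0$. This contradicts (i), because $V'$ has
finite codimension.
\end{proof}

By Eq.~(\ref{eq:Lbar}), if $u\in\cH^0$ and $(\cL-\lambda)u\in\cH^\infty$, then
$u\in\cH^\infty$. In particular $G$ and $V$ lie in $\cH^\infty$. By (i), the
self-adjoint operator $\cK$ is Fredholm, so $\cL-\lambda:\cH^0\to\cH^{-1}$ is
Fredholm of index zero.

The projections onto $G$, $V$, and $V'$ commute with $\cL$. So the three spaces
are $\cK$-orthogonal, and $\ker\cK\subset G$. The form $\sigma$ is nondegenerate
on $G$ and vanishes on $\cT$, which has half the dimension. Hence
\begin{equation}\label{eq:lagr}
u\in G\ \text{ and }\ \sigma(\mathsf t_i,u)=0\ \text{ for all } i
\quad\Longrightarrow\quad u\in\cT .
\end{equation}

\begin{lemma}\label{lem:Q0}
There is a form $Q_0\ge0$ with null space $\cT$ such that $Q_0(u,\cL u)=0$ for
$u\in\cH^2$, and $Q_0(u)\gtrsim\|u\|_1^2$ for $u\perp\cT$. The forms
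$Q_0(\theta)=Q_0\circ R_\theta^{-1}$ are admissible, and
\begin{equation}\label{eq:Q0}
Q_0(\theta)(u)=\oint(a_0u'^2+a_1u'Ju)+U_0(u,u).
\end{equation}
Here $a_0$ and $a_1$ are smooth in $(\theta,x)$, and $U_0$ is bounded on
$\cH^0\times\cH^0$ and smooth in $\theta$.
\end{lemma}

\begin{proof}
With subscripts denoting the components in (i), set
\[
Q_0(u)=|\langle\cK\cL u_V,\cL u_V\rangle|+|\langle\cK\cL u_{V'},\cL u_{V'}\rangle|
+\sum_i\sigma(\mathsf t_i,u)^2 .
\]
This is a quadratic form because $\cK$ has a fixed sign on each of $V$ and $V'$.
Every term is conserved by $\cL$. The null space is $\cT$, by definiteness and
Eq.~(\ref{eq:lagr}). The form differs from $\pm\langle\cK\cL u,\cL u\rangle$ by a
form of finite rank built from vectors in $\cH^\infty$.

By Eqs.~(\ref{eq:pair}) and~(\ref{eq:Lbar}),
$\langle\cK y,y\rangle=-\oint(vy^2+\chi\,y|D|^{-1}y)$ up to a form bounded on
$\cH^{-1}$. We substitute $y=\cL u$ and integrate by parts, using that $[J,v]$ is
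smoothing. This gives Eq.~(\ref{eq:Q0}) with $a_0=|v|^3$, and the computation is
the same at every $\theta$. Thus $\|u\|_1^2\lesssim Q_0(u)+\|u\|_0^2$. Since
$\cH^1$ embeds compactly in $\cH^0$, the form is coercive on the orthogonal
complement of its null space.
\end{proof}

We now correct $Q_0$ for the nonresonant terms. Let $\varpi_1=-(\Omega,\chi)$.
For a form depending on $\theta$, write
$(\mathcal DQ)(u)=\partial_1Q(u)+2Q(u,Du)$. Then $\mathcal DQ_0=0$.

\begin{lemma}\label{lem:Q1}
There are uniformly admissible forms $Q_1(\theta)$, smooth in $\theta$, such that
\begin{equation}\label{eq:Q1}
\mathcal DQ_1=-\cS,\qquad
\cS(\theta)(u):=2Q_0(\theta)(u,L(\theta)u)+\varpi_1\cdot\partial Q_0(\theta)(u).
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\cS$ has the shape~(\ref{eq:adm}), with $a$ Lipschitz and $U$
bounded on $\cH^0\times\cH^1$, both smooth in $\theta$. The $a_0$ term of
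Eq.~(\ref{eq:Q0}) contributes
\[
\oint(3a_0b'-a_0'b)u'^2+2\oint a_0\big(b''u+(Bu)'\big)u' .
\]
The $a_1$ term contributes $\oint a_1u'[J,b]u'$, together with terms in which one
factor needs no derivative. The operator $\partial_x[J,b]$ is bounded on $L^2$.
Indeed, its Fourier matrix element $(n,n')$ vanishes unless $nn'<0$, so it is at
most $2|n-n'||\hat b_{n-n'}|$, which is summable. One integration by parts
therefore gives the required bound. The contributions of $U_0$ and of
$\varpi_1\cdot\partial Q_0$ have this shape already.

Equation~(\ref{eq:avL}) and $Q_0(u,\cL u)=0$ imply that
$\Av\cS(\theta+s)(e^{sD}u)=0$. An integration by parts in $s$ then shows that
\[
Q_1(\theta)(u)=-\Av\,(s-\pi)\,\cS(\theta+s)(e^{sD}u)
\]
solves Eq.~(\ref{eq:Q1}). Because $e^{sD}$ is a translation, the leading
coefficient of $Q_1$ is Lipschitz. Its lower order part
\[
U_1(u,\tilde u)=-\Av\,(s-\pi)\,U(\theta+s)(e^{sD}u,e^{sD}\tilde u)
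\]
is bounded on $\cH^0\times\cH^1$. The same integration by parts gives
\[
U_1(u,D\tilde u)=-U_1(Du,\tilde u)-\partial_1U_1(u,\tilde u)-U(u,\tilde u)
+\Av U(\theta+s)(e^{sD}u,e^{sD}\tilde u).
\]
The right side is $O(\|u\|_1\|\tilde u\|_1)$. So $U_1$ is also bounded on
$\cH^1\times\cH^0$.
\end{proof}

\subsection{Approximate Solution}

\begin{lemma}\label{lem:Z}
There are smooth periodic $\cH^2$-valued functions $Z_1(\theta)$ and
$Z_2(\theta)$, and a vector $\varpi_2\in\mathbb R^\ell$, such that
$Z=Z_0+\epsilon^2Z_1+\epsilon^4Z_2$ and
$\varpi=(1,0)+\epsilon^2\varpi_1+\epsilon^4\varpi_2$ satisfy
\begin{equation}
\mathcal E:=DZ+\epsilon^2X(Z)-\varpi\cdot\partial Z=O_{\cH^1}(\epsilon^6).
\end{equation}
\end{lemma}

\begin{proof}
For a smooth periodic $\cH^1$-valued function $\cF(\theta)$, define
\[
\bar\cF=\Av e^{-sD}\cF(\theta+s),\qquad
\mathcal I\cF=\Av\,(s-\pi)e^{-sD}\cF(\theta+s).
\]
Then $(\partial_1-D)\mathcal I\cF=\cF-\bar\cF$. This equation also shows that
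$\mathcal I\cF$ is smooth with values in $\cH^2$, which restores the derivative
lost by $X$.

At order $\epsilon^2$ we need
$(\partial_1-D)Z_1=X_0(Z_0)-\varpi_1\cdot\partial Z_0$. The right side averages
to zero by Eq.~(\ref{eq:QP}). We may thus take
\[
Z_1=Y+R_\theta\,y(\theta_2),\qquad Y=\mathcal IX_0(Z_0),
\]
with $y$ still free. At order $\epsilon^4$, the operator $\mathcal I$ supplies
$Z_2$ if the source averages to zero. By Eq.~(\ref{eq:avL}), this condition reads
\begin{equation}\label{eq:solv}
(\cL+\chi\partial_2)y-\varpi_2\cdot\mathsf t=-R_\theta^{-1}\bar\cF,\qquad
\cF=LY+X_1(Z_0)-\varpi_1\cdot\partial Y .
\end{equation}
The right side depends only on $\theta_2$.

The terms of $\cF$ are cubic or quintic in $Z_0$, so its amplitudes contain only
the harmonics $e^{il\theta_2}$ with $l=\pm1,\pm3,\pm5$. The harmonic $l=5$ comes
from five conjugated amplitudes and has only positive frequencies in $\theta_1$.
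Averaging keeps only the frequency $-\omega_j$ in the $j$th amplitude, so it
removes this harmonic. Hence $R_\theta^{-1}\bar\cF$ contains only
$l=0,\pm2,\pm4$. For the nonzero $l$, condition (ii) and the Fredholm property
solve Eq.~(\ref{eq:solv}) in $\cH^\infty$.

Let $\cF_0$ be the coefficient with $l=0$. We must choose $\varpi_2$ so that
$\sigma(\cF_0-\varpi_2\cdot\mathsf t,\cdot)$ vanishes on $\ker\cK$. By linear
algebra and Eq.~(\ref{eq:lagr}), this is possible if
$\sigma(\mathsf t_i,\cF_0)=0$ for each $i$. To check this we use time reversal,
which is complex conjugation $z\mapsto z^*$ of the amplitudes. It anticommutes
with $D$ and $X$, and $Z_0(-\theta)=Z_0(\theta)^*$. It follows that
$Y(-\theta)=Y(\theta)^*$ and $\cF(-\theta)=-\cF(\theta)^*$. So $\cF_0$ has
imaginary amplitudes. It is thus orthogonal to the vectors $D^{-1}\mathsf t_i$,
whose amplitudes are real.

Taylor's theorem and Lemma~\ref{lem:b} now bound $\mathcal E$.
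\end{proof}

\subsection{Lifetime Estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) While $z$ is near $\mathcal O$, the implicit function theorem gives $C^1$
phases $\theta(t)$ with
\[
z=Z(\theta)+w,\qquad \langle w,\partial_iZ_0(\theta)\rangle=0,\qquad
\|w(0)\|_1\lesssim\rho .
\]
The error obeys
\begin{equation}\label{eq:w}
\dot w=Dw+\epsilon^2\big[L(\theta)w+D(\tilde bw)+\mathcal N\big]+\mathcal E
-(\dot\theta-\varpi)\cdot\partial Z,
\end{equation}
where
\[
\tilde b=b[z]-b_0[Z_0],\qquad
\mathcal N=D\big((b[z]-b[Z])Z-(db_0[Z_0]w)Z_0\big).
\]
Lemma~\ref{lem:b} gives $\|\tilde b\|_\cM\lesssim\epsilon^2+\|w\|_1$ and
$\|\mathcal N\|_1\lesssim(\epsilon^2+\|w\|_1)\|w\|_1$.

We differentiate the orthogonality conditions in time. The terms from the free
flow cancel, because $D$ is skew and $\partial_1Z_0=DZ_0$. The matrix multiplying
$\dot\theta-\varpi$ is close to the Gram matrix of the $\mathsf t_i$. Therefore
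\[
|\dot\theta-\varpi|\lesssim\epsilon^2\|w\|_1+\epsilon^6 .
\]

Now let $Q=Q_0(\theta)+\epsilon^2Q_1(\theta)$. For small $\epsilon$, the quantity
$Q(w)$ is comparable to $\|w\|_1^2$. In its time derivative, the terms
$\mathcal DQ_0$ and $\epsilon^2(\cS+\mathcal DQ_1)$ vanish. What remains is
\begin{align*}
\frac{d}{dt}Q(w)={}&\epsilon^4\big[\varpi_2\cdot\partial Q(w)+\varpi_1\cdot\partial Q_1(w)+2Q_1(w,Lw)\big]
+2\epsilon^2Q\big(w,D(\tilde bw)+\mathcal N\big)\\
&+2Q(w,\mathcal E)+(\dot\theta-\varpi)\cdot\big[\partial Q(w)-2Q(w,\partial Z)\big].
\end{align*}
We use Eq.~(\ref{eq:noloss}) for the terms containing $Lw$ and $D(\tilde bw)$.
Since $\partial_iZ_0$ lies in the null space of $Q_0(\theta)$, we also have
$|Q(w,\partial_iZ)|\lesssim\epsilon^2\|w\|_1$. Altogether
\begin{equation}
\Big|\frac{d}{dt}Q(w)\Big|\lesssim\epsilon^2\|w\|_1^3+\epsilon^4\|w\|_1^2+\epsilon^6\|w\|_1 .
\end{equation}

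Initially $Q(w)\le C_0\rho^2$ for a constant $C_0$. As long as
$Q(w)\le2C_0\rho^2$, the right side is $O(\epsilon^2\rho^3)$, because
$\epsilon^2\le\rho$. So this bound persists for $|t|\le c_1/(\epsilon^2\rho)$.
During that time $\|z\|_1$ is bounded and the solution continues. Also
$\delta(0,t)\lesssim\epsilon^2$, so Eq.~(\ref{eq:A}) gives the bound on $A$.

(b) Take $Z=Z_0+\epsilon^2Y$ and $\dot\theta=(1,0)+\epsilon^2\varpi_1$, with no
modulation. This uses no stability assumption and leaves a residual
$O_{\cH^1}(\epsilon^4)$. While $\|w\|_1\le1$, Eq.~(\ref{eq:basic}) and
Lemma~\ref{lem:b} give
\[
\frac d{dt}\|w\|_1^2\lesssim\epsilon^2\|w\|_1^2+\epsilon^4\|w\|_1 .
\]
Gronwall's inequality keeps $\|w\|_1$ below $1$ up to the stated time.
\end{proof}

\section{Spectral Aspects}\label{spectral}

We now fix $k$. In this section $a$ and $b$ denote mode frequencies, and we set
\begin{equation}
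\omega=\omega_k,\qquad \gamma=\frac1{\omega^2-1},\qquad
e(a)=\int_0^1t^a\Big[1-\frac1{(1+t)^2}\Big]dt,\qquad
\Gamma=\frac1\omega\Big[\frac14-e(\omega)-\gamma\Big].
\end{equation}
The bracket in the integral lies between $3t/4$ and $3/4$, so
\begin{equation}\label{eq:e}
\frac3{4(a+2)}\le e(a)\le\frac3{4(a+1)} .
\end{equation}

\subsection{What are the couplings?}\label{couplings}

Closed expressions for the TTF coefficients appear in Ref.~\cite{GMLL}. We need a
form that can be estimated for all $k$ at once.

\begin{lemma}\label{lem:hess}
Take $\zeta_j=\delta_{jk}$ and $\chi=0$, and put
$\alpha_n=u_{k+n}/\sqrt{\omega+2n}$ for $n\ge-k$. Then
\begin{equation}\label{eq:hess}
\langle\cK u,u\rangle=4H(\zeta)(\re u_k)^2+\sum_{n\ne0}F(\omega+2n)|\alpha_n|^2
+2\sum_{n=1}^kO_n\re(\alpha_n\alpha_{-n}),
\end{equation}
where
\begin{equation}\label{eq:F}
F(a)=a\Gamma-1+e(a)+
\begin{cases}
\dfrac{a(a-\omega)}{a^2-1}+\dfrac{2a\omega}{a^2-\omega^2},&a>\omega,\\[3mm]
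\dfrac{a(\omega-a)}{\omega^2-1}+\dfrac{2a^2}{\omega^2-a^2},&a<\omega,
\end{cases}
\end{equation}
and, with $a=\omega+2n$ and $b=\omega-2n$,
\begin{equation}\label{eq:O}
O_n=\sqrt{\frac{ab\,(b^2-1)}{a^2-1}}\;
\Big[\frac1{2n}-\frac1{4\omega}+\frac{\omega+n}{\omega^2-1}\Big].
\end{equation}
\end{lemma}

\begin{proof}
In this proof we label the modes by frequency. We have
\[
M[z]=\sum_{a,b}\frac{\bar z_az_bM^+_{ab}-\re(z_az_b)M^-_{ab}}{\sqrt{(a^2-1)(b^2-1)}},
\qquad M^\pm_{ab}=\frac1{\mathsf n_a\mathsf n_b}\int_0^x(p_ap_b\pm q_aq_b).
\]
Let $a\ge b$, $s=(a\mp b)/2$, and $\mathsf s_n=\sin2nx$.
Equation~(\ref{eq:square}) gives
\begin{align}
M^\pm_{ab}&=(\pm ab-1)\frac{\mathsf s_s}{2s}+\frac{\cos(a\pm b)x-\cos2x\cos2sx}{\sin2x}\nonumber\\
&=(b^2-1)\frac{\mathsf s_s}{2s}\mp2\sum_{i=1}^{(b-1)/2}(\mathsf s_{s\pm2i}-\mathsf s_s).
\label{eq:M}
\end{align}
The second line follows by telescoping, and $\mathsf s_s/2s$ means $x$ when $s=0$.

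Write $(f,g)=\pi^{-1}\int_0^{\pi/2}Wfg$. Since
$\mathsf s_n/\sin x=2\sum_{j=1}^n\cos(2j-1)x$, the part $\csc^2x$ of $W$
contributes $\min(n,n')$ to $(\mathsf s_n,\mathsf s_{n'})$. The part $\cos2x$
contributes nothing when $n-n'$ is even.

The time average in Eq.~(\ref{eq:H}) pairs only terms with the same $s$. Suppose
first that $s>0$. Equation~(\ref{eq:M}) gives $(M^-_{ab},\mathsf s_{s+2i})=0$ for
all $i\ge0$. Hence $(M^-,M^+)=0$, which is the selection rule. For two pairs with
the same sign and with $b\le b'$, we use
$8\sum_{i,i'}\min(i,i')=(b^2-1)(3b'-b)/6$ to obtain
\begin{equation}\label{eq:MM}
(M^\pm_{ab},M^\pm_{a'b'})=(b^2-1)\Big[\frac{3b'-b}6\pm\frac{b'^2-1}{4s}\Big].
\end{equation}

For $s=0$ we also need $(x,x)=\ln2-\frac14=:c_0$ and, for even $n$,
\[
(x,\mathsf s_n)=n\int_0^1\frac{t^n\,dt}{1+t}+\frac n{4(n^2-1)} .
\]
The first term comes from $\csc^2x$ and the series
$x=\sum_{l\ge1}(-1)^{l+1}\mathsf s_l/l$, whose Abel means lie between $0$ and $x$.
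The second comes from $\cos2x$. Induction on $b$ now gives
\[
2\sum_{i=1}^{(b-1)/2}(x,\mathsf s_{2i})
=\frac{b^2-1}2\int_0^1\frac{t^{b-1}dt}{1+t}+\frac{(b-1)^2}{4b}=(b^2-1)\,r(b),
\qquad r(b):=\frac{1-e(b)}{2b}.
\]
Thus, for $a\ge b$,
\begin{equation}\label{eq:MM0}
\frac{(M^+_{aa},M^+_{bb})}{(a^2-1)(b^2-1)}=c_0-r(a)-r(b)+\frac{3a-b}{6(a^2-1)} .
\end{equation}

We can now collect terms. First,
\[
H(\zeta)=\gamma^2\big[(M^+_{\omega\omega},M^+_{\omega\omega})+\tfrac12(M^-_{\omega\omega},M^-_{\omega\omega})\big]
=c_0-2r(\omega)+\frac{\gamma\omega}2-\frac1{8\omega}.
\]
For $a>b$, the coefficient of $2|z_a|^2|z_b|^2$ in $H$ is
\[
\frac{(M^+_{aa},M^+_{bb})+(M^+_{ab},M^+_{ab})+(M^-_{ab},M^-_{ab})}{(a^2-1)(b^2-1)}
=c_0-r(a)-r(b)+\frac{a-b}{2(a^2-1)}+\frac b{a^2-b^2}.
\]
Setting one frequency equal to $\omega$, doubling, and subtracting
$\Omega=2H(\zeta)$ gives Eq.~(\ref{eq:F}) after the change to $\alpha_n$. For
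$a+b=2\omega$ with $a>b$, the coefficient of $2\re(\bar z_\omega^2z_az_b)$ is
\[
\frac{2(M^+_{a\omega},M^+_{\omega b})+(M^-_{\omega\omega},M^-_{ab})}{(\omega^2-1)\sqrt{(a^2-1)(b^2-1)}},
\]
which equals $O_n/\sqrt{ab}$ by Eq.~(\ref{eq:MM}).
\end{proof}

As a check, $k=0$ gives $H(\zeta)=5/16$. After conversion to the normalization and
origin time gauge of Ref.~\cite{BR}, this reproduces the frequency shift
$153\epsilon^2/4\pi$ found there.

\subsection{Frequency Bounds}

For $1\le n\le k$, let $a=\omega+2n$ and $b=\omega-2n$, and set
\[
h=\frac{2n}\omega,\qquad \Sigma=F(a)+F(b),\qquad \Delta=F(a)-F(b),\qquad
S=\sqrt{\Sigma^2-4O_n^2}.
\]

\begin{lemma}\label{lem:block}
We have $\Sigma>2O_n>0$, and
\begin{equation}\label{eq:block}
2-\tfrac52h<S<2-\tfrac34h,\qquad 2-\tfrac35h<\Delta<\tfrac52,\qquad S+\Delta<4-h .
\end{equation}
\end{lemma}

\begin{proof}
Put $\kappa=1+\gamma$, $P=\gamma(a^2-1)=1+\kappa h(2+h)$, and $\tau=1+(1-h/2)/P$.
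Since $\omega\ge5$ and $2/\omega\le h\le1-3/\omega$, we have
\[
\gamma\le\tfrac1{24},\qquad \gamma\le\tfrac15h(1-h),\qquad \kappa h^2<1,\qquad
(1+h)^2\le P\le\min\{\kappa(1+h)^2,(1+\kappa h)^2\}.
\]
Define the positive numbers
\[
\Sigma_0=\tau(1-\kappa h^2)/h,\qquad S_0=\tau\,[1-h^2+\gamma(2-h^2)].
\]
Equation~(\ref{eq:O}) reads $4h^2O_n^2=\tau^2(1-h^2)P(P-4\kappa h)$. Expanding this
and Eq.~(\ref{eq:F}) gives the identities
\begin{align}
\Sigma_0^2-4O_n^2&=S_0^2,\\
\cR:=\Sigma-\Sigma_0&=\frac{\kappa h}P\big[h(1-h^2)-\gamma(4-2h+h^3)\big]+\frac{h^2}{4-h^2}+d_1,\label{eq:R}\\
\Delta&=2-2\gamma h+\frac{\kappa h^2}P\big[h+h^2-\gamma(2-h-h^2)\big]-\frac{h^3}{2(4-h^2)}-d_2,\label{eq:Delta}
\end{align}
where $d_1=e(a)+e(b)-2e(\omega)$ and $d_2=2he(\omega)+e(b)-e(a)$. We bound the
weight in the integral for $e$ by $3/4$, and use $(a+1)(b+1)\ge8(\omega-1)$ and
Eq.~(\ref{eq:e}). This yields
\[
0<d_1\le\tfrac3{16}\kappa h^2<\tfrac15h^2,\qquad
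5\gamma h\le2he(\omega)\le d_2\le\frac{3h}2\Big[\frac1{\omega+1}+\frac\omega{8(\omega-1)}\Big]<\frac h2 .
\]

The bracket in Eq.~(\ref{eq:R}) is positive, because $4\gamma<h(1-h)$. So $\cR>0$,
$\Sigma>2O_n$, and $S>S_0$. Moreover
\[
S_0\ge\kappa\tau(1-h^2)\ge1-h^2+\frac{(1-h/2)(1-h)}{1+h}
=2-\frac52h+\frac{h^2(2-h)}{1+h},
\]
which proves the lower bound on $S$.

Next, $S^2=S_0^2+2\Sigma_0\cR+\cR^2$ and $h\Sigma_0\le S_0$, so $S\le S_0+\cR/h$.
Collecting the terms with denominator $P$ gives
\[
S\le1-h^2+\frac{(1-h^2)(1+h/2)}P+2\gamma\Big[1-\frac{1-h}P\Big]+\frac h{4-h^2}+\frac h5 .
\]
The square bracket is at most $(1+2\kappa)h<\frac{13}4h$. Using $P\ge(1+h)^2$ in
the preceding term, we find
\begin{equation}\label{eq:Sup}
S\le2-\frac{21}{20}h-\frac{h^3}{1+h}+\frac{h^3}{4(4-h^2)}+\frac{13}2\gamma h<2-\frac34h .
\end{equation}

The third term of Eq.~(\ref{eq:Delta}) lies between $\frac3{10}h^3$ and
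$h^3/(1+h)+\gamma h/2$. Hence
\begin{equation}\label{eq:Dup}
2-\frac h{12}-\frac h2\le\Delta\le2+\frac{h^3}{1+h}-\frac{h^3}{2(4-h^2)}-\frac{13}2\gamma h .
\end{equation}
This gives the bounds on $\Delta$. Adding the upper bounds in
Eqs.~(\ref{eq:Sup}) and~(\ref{eq:Dup}) gives the last claim.
\end{proof}

We can therefore diagonalize Eq.~(\ref{eq:hess}) by a Bogoliubov transformation.
For $1\le n\le k$, set
\[
\beta_{\pm n}=\alpha_{\pm n}\cosh\vartheta+\bar\alpha_{\mp n}\sinh\vartheta,\qquad
\tanh2\vartheta=2O_n/\Sigma,\qquad \Lambda_{\pm n}=(S\pm\Delta)/2 .
\]
For $n>k$, set $\beta_n=\alpha_n$ and $\Lambda_n=F(\omega+2n)$. The transformation
is symplectic and preserves $|\alpha_n|^2-|\alpha_{-n}|^2$. The single mode solves
Eq.~(\ref{eq:QP}) for every $\chi$, with $\Omega=2H(\zeta)-\chi/\omega$, and then
\begin{equation}\label{eq:diag}
\langle\cK u,u\rangle=4H(\zeta)(\re u_k)^2
+\sum_{n\ne0}\Big(\Lambda_n+\frac{2n\chi}\omega\Big)|\beta_n|^2 .
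\end{equation}
The operator $\cL$ rotates each $\beta_n$ at the frequency shown in parentheses.
The QP family will bifurcate at $\chi_0=-\omega\Lambda_1/2$, where these
frequencies are
\[
\lambda_n=\Lambda_n-n\Lambda_1 .
\]

\begin{lemma}\label{lem:freq}
The following hold for every $k\ge0$.
\begin{enumerate}
\item[(a)] No $\Lambda_n$ vanishes, $\Gamma\ne0$, and $\Lambda_1>\max(0,2\Gamma)$.
\item[(b)] If $n\ge2$, then $\lambda_n<0$. If also $1\le m\le k$, then
$\lambda_{-m}>0$ and $\lambda_n+\lambda_{-m}\ne0$.
\item[(c)] No $|\lambda_n|$ equals $\omega\Lambda_1$ or $2\omega\Lambda_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a>\omega$ we have $F(a)=a\Gamma+\psi(a)$, where
\[
\psi(a)=e(a)+\frac{2a\omega}{a^2-\omega^2}-\frac{a\omega-1}{a^2-1}.
\]
The rational part has positive coefficients as a series in $1/a$. So $\psi$ is
positive and decreases to zero.

Suppose first that $k=0$. Then $\Gamma=\ln2-\frac{17}{24}$ lies between $-0.016$
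and $-0.015$, so $\Lambda_n$ is strictly decreasing. Equation~(\ref{eq:e}) gives
$\psi(15)>0.26$ and $\psi(17)<0.24$. Hence $\Lambda_6>0>\Lambda_7$, which proves
(a). The $\lambda_n$ decrease strictly from $\lambda_1=0$, and
$\lambda_3>-3\Lambda_1>\lambda_4$ and $\lambda_6>-6\Lambda_1>\lambda_7$. This
proves (b) and (c).

Now let $k\ge1$, so that $0<\omega\Gamma<\frac14$. Lemma~\ref{lem:block} gives
\begin{equation}\label{eq:low}
\Lambda_1>2-\frac{31}{10\omega}>\frac54,\qquad
-\frac54<\Lambda_{-m}<-\frac{3m}{20\omega}\quad(1\le m\le k).
\end{equation}
All $\Lambda_n$ with $n\ge1$ are positive, so (a) holds.

For $n>k$, put $\xi=1+2n/\omega\ge\frac95$. From $e(a)<e(\omega)$,
$e(\omega)\ge1/(2\omega)$, and $(a\omega-1)/(a^2-1)\ge1/\xi-\gamma$ we obtain
\[
\Lambda_n\le\Xi(\xi)-\frac{\xi-1}{2\omega},\qquad
\Xi(\xi)=\frac\xi4+\frac{2\xi}{\xi^2-1}-\frac1\xi .
\]
The function $\Xi$ is convex for $\xi>1$, and
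\[
\Xi(\tfrac95)<1.51,\qquad \Xi(2)=\tfrac43,\qquad \Xi(3)=\tfrac76,\qquad
\Xi(\tfrac{27}5)<1.55 .
\]
Together with Lemma~\ref{lem:block} and Eq.~(\ref{eq:low}), this gives the first
three lines of
\begin{equation}\label{eq:high}
\Lambda_n<
\begin{cases}
2-n/\omega,&1\le n\le k+1,\\
2,&1\le n\le\omega,\\
\Lambda_1,&\omega\le n\le2\omega+1,\\
(n-2\omega)\Lambda_1,&n\ge2\omega+1 .
\end{cases}
\end{equation}
The last line follows because $\Lambda_{n+1}-\Lambda_n<2\Gamma<\Lambda_1$ for $n>k$.

Equations~(\ref{eq:low}) and~(\ref{eq:high}) give $\lambda_n<0$ for $n\ge2$, and
$0<\lambda_{-m}<k\Lambda_1$. For the sum
\[
\lambda_n+\lambda_{-m}=\Lambda_n+\Lambda_{-m}-(n-m)\Lambda_1
\]
there are five cases.
\begin{itemize}
\item If $n<m$, it is positive because $\Lambda_{-m}>-\Lambda_1$.
\item If $n=m$, it equals $S>0$.
\item If $(n,m)=(2,1)$, it is negative, because $\Lambda_2<2-2/\omega$ while
$\Lambda_1-\Lambda_{-1}>2-6/(5\omega)$.
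\item If $n=m+1\ge3$, it is negative, because
$\Lambda_n+\Lambda_{-m}<2-33/(10\omega)<\Lambda_1$.
\item If $n\ge m+2$, it is negative, because Eq.~(\ref{eq:high}) gives
$\Lambda_n<(n-m)\Lambda_1$.
\end{itemize}
This proves (b).

For (c) it remains to consider $|\lambda_n|=n\Lambda_1-\Lambda_n$ with $n\ge2$.
For $n\le\omega$ it is less than $\omega\Lambda_1$. For $\omega<n\le2\omega+1$ it
is not an integer multiple of $\Lambda_1$. For larger $n$ it exceeds
$2\omega\Lambda_1$.
\end{proof}

\subsection{Bifurcation Results}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Consider first the single mode with $\chi=0$. Let $G$ be the plane of the
amplitude $u_k$. Let $V$ be spanned by the finitely many planes $\beta_n$ with
$\Gamma\Lambda_n<0$, and let $V'$ be spanned by the rest. No $\Lambda_n$ vanishes,
and $\Lambda_n/\omega_{k+n}\to\Gamma\ne0$. So condition (i) follows from
Eq.~(\ref{eq:diag}).

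To construct the family, we work in the Banach space of real amplitudes with norm
$\sum_{r\ge0}\|z\|_{r+1}/r!$. Its elements satisfy $z_j=O(e^{-\omega_j})$. The
cubic map $\nabla H$ is bounded on $\cH^1$ and commutes with $e^{sD}$. By the
Leibniz rule it is also bounded on this space. We write
$\zeta_j=\delta_{jk}+y_j$ with $y_k=0$, and solve the $k$th component of
Eq.~(\ref{eq:QP}) for $\Omega$. The other components form a smooth equation
$\Psi(\chi,y)=0$, with $\Psi(\chi,0)=0$.

We apply the theorem of Crandall and Rabinowitz~\cite{CR}. It requires that
$d_y\Psi(\chi_0,0)$ have a kernel spanned by one vector $y_0$, and a closed range
of codimension one which does not contain $\partial_\chi d_y\Psi(\chi_0,0)y_0$.
It then provides a smooth curve of zeros
\[
\chi=\chi_0+O(s),\qquad y=sy_0+O(s^2).
\]
Here $d_y\Psi(\chi,0)$ is the restriction of the operator $\cK$ of
Eq.~(\ref{eq:diag}). At $\chi_0$ it is diagonal outside a finite symmetric block,
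with entries tending to $\Gamma-\Lambda_1/2<0$. By Lemma~\ref{lem:freq}, its
kernel is spanned by the real vector $y_0$ with $\beta_n=\delta_{n1}$, and its
range is $y_0^\perp$. Finally, $\langle\partial_\chi\cK\,y_0,y_0\rangle=2/\omega\ne0$.
So the curve exists. Along it
\[
E-\omega N=2s^2+O(s^3),
\]
so the temperatures for small $s>0$ fill an interval $(\omega,T_k)$. These
solutions have $\ell=2$.

It remains to check strong stability. At $s=0$, with $\chi=\chi_0$, the operator
$\cL:\cH^1\to\cH^0$ has discrete spectrum. It consists of $0$, with algebraic
multiplicity four, and the points $\pm i\lambda_n$ with $n\ne0,1$. By
Lemma~\ref{lem:freq}(b), the three sets
\[
\{0\},\qquad \{\pm i\lambda_n:n<0\},\qquad \{\pm i\lambda_n:n\ge2\}
\]
are disjoint. The form $\langle\cK u,u\rangle$ is positive definite on the
spectral subspace of the second set. It is uniformly negative on that of the
third.

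We surround each of the first two sets by small contours, symmetric under
$\lambda\mapsto-\lambda$ and $\lambda\mapsto\bar\lambda$. The operator $\cK$ is
norm continuous in $s$ on both $\cH^0$ and $\cH^1$. So for small $s$ the resolvent
of $\cL$ exists on these contours and is continuous as a map $\cH^0\to\cH^1$. Let
$G$ and $V$ be the ranges of the two Riesz projections, and let $V'$ be their
common kernel. The symmetry of the contours makes the projections real and the
splitting $\sigma$-orthogonal. The dimensions and the definiteness persist by
continuity, and $\cT\subset\ker\cL\subset G$. This proves (i).

By Lemma~\ref{lem:freq}(c), the points $2i\chi_0=-i\omega\Lambda_1$ and
$4i\chi_0=-2i\omega\Lambda_1$ lie in the resolvent set at $s=0$. By continuity,
$2i\chi$ and $4i\chi$ lie in the resolvent set for small $s$. This proves (ii).
\end{proof}

\end{document}
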